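# Derived equivalence for all homogeneous simple flops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bondal–Orlov–Kawamata DK conjecture for every simple flop whose roof is a rational homogeneous variety. The result holds in all dimensions, for local and global models, and in families. We also prove that the Calabi–Yau pairs attached to these roofs are derived equivalent. The proof is uniform in the Dynkin type. It rests on attaching a full exceptional collection on $G/B$ to the eigenvalues of quantum multiplication, continuously over the whole Kähler parameter space. We construct an equivariant version of this collection near the boundary of the parameter space, where only $\mathbb P^1$ matters, and extend it to the interior by a Hartogs-type theorem.

## 1. Introduction

We work over $\mathbb C$ and write $D(V)=D^b(\operatorname{coh}V)$. All functors are derived, and $\operatorname{Hom}$ includes all degrees.

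A *homogeneous roof* is a variety $W=G/P$ of Picard rank two whose projections $p_\pm:W\to Y_\pm$ are both $\mathbb P^{r-1}$-bundles. Put $L=\mathcal O(1,1)$, so that $\omega_W=L^{-r}$, and write $F(k)=F\otimes L^k$.

A *simple flop of type $W$* is a birational map $V_+\dashrightarrow V_-$ of smooth quasi-projective varieties with the following structure.

* There are smooth subvarieties $C_\pm\subset V_\pm$ with a common blow-up $\phi_\pm:\widetilde V\to V_\pm$ and a common exceptional divisor $E$.
* The diagram $C_+\leftarrow E\to C_-$ is smooth and projective over a variety $M$, and each of its fibres is isomorphic to $Y_+\leftarrow W\to Y_-$.

Kanemitsu [Kan] showed that every K-equivalence of smooth projective varieties that is resolved by one smooth blow-up on each side comes from a family of roofs, not necessarily homogeneous. The homogeneous roofs have types
$$A_{r-1}\times A_{r-1},\quad A^M_r,\quad A^G_{2r-2},\quad C_{3r/2-1},\quad D_r,\quad F_4,\quad G_2 .$$
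The only other known roof has type $G_2^\dagger$. The DK conjecture [BO, Kaw] predicts that $D(V_+)\simeq D(V_-)$.

### Previous results

Derived equivalence was known for standard flops, of type $A_{r-1}\times A_{r-1}$ [BO], and for Mukai flops, of type $A_r^M$ [Kaw, Nam]. It was also known, at least for local models, in six further cases:

* $C_2$, by Segal [Se];
* $G_2$, by Ueda [Ue], following Kuznetsov [Ku2];
* $A_4^G$, by Morimura [Mo] and Donovan–Hara–Kapustka–Rampazzo [DHKR];
* $D_4$, by Xie [Xie] and Hara [Ha2];
* $D_5$, by Rampazzo–Xie [RX];
* $G_2^\dagger$, by Hara [Ha1] and Xie [Xie].

These six cases were treated by explicit mutations or explicit tilting bundles. To my knowledge the types $A^G_{2r-2}$ and $C_{3r/2-1}$ for $r\ge4$, $D_r$ for $r\ge6$, and $F_4$ were open.

### New results

**Theorem A.** *For every homogeneous roof $W$ and every simple flop of type $W$ there is an equivalence $\Phi:D(V_+)\to D(V_-)$. If $f_\pm:V_\pm\to V_0$ are proper morphisms with $f_+\phi_+=f_-\phi_-$, then $f_{+*}\simeq f_{-*}\circ\Phi$.*

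Together with [Ha1, Xie], this covers every known type of simple flop.

**Theorem B.** *Let $W$ be a homogeneous roof, let $s\in H^0(W,L)$ be general, and let $Z_\pm\subset Y_\pm$ be the zero loci of $p_{\pm*}s$. Then $D(Z_+)\simeq D(Z_-)$.*

This proves the conjecture of Kapustka–Rampazzo [KR] for homogeneous roofs. In type $A^G_{2k}$ with $k\ge 2$, Rampazzo [Ra2] showed that $Z_\pm$ are non-birational Calabi–Yau manifolds of Picard rank one and dimension $k^2-1$. They are therefore non-birational Fourier–Mukai partners for every $k\geq2$.

Both theorems follow from a statement about $W$ alone. A *Lefschetz centre* is a subcategory $\mathcal B$, generated by an exceptional collection, such that
$$D(W)=\langle\mathcal B,\mathcal B(1),\dots,\mathcal B(r-1)\rangle .$$
An *elementary move* splits such a collection as $\mathcal B=\langle\mathcal A,\mathcal A'\rangle$ and replaces it by $\langle\mathcal A',\mathcal A(1)\rangle$, or does the reverse.

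**Theorem C.** *The subcategories $p_+^*D(Y_+)$ and $p_-^*D(Y_-)$ are connected by a finite chain of elementary moves, through Lefschetz centres that all contain $\mathcal O_W$.*

The proof does not make the moves explicit and does not produce tilting bundles.

### Method and credit

The guiding picture is that exceptional objects correspond to eigenvalues of quantum multiplication, and that rotating the spectrum corresponds to twisting by a line bundle. It comes from Dubrovin [Du], Galkin–Golyshev–Iritani [GGI] and Kuznetsov–Smirnov [KS]. Theorem 7.1 proves a categorical form of this picture for $G/B$. Along the way it gives a new proof that flag varieties have full exceptional collections, a theorem of Samokhin–van der Kallen [SvdK].

Sections 3–6 work equivariantly for a one-dimensional torus. Near the boundary of the parameter space, the collections come from a relative version of Halpern-Leistner's weight decompositions [HL]. The main new step is that Bochner's tube theorem extends them to the whole space. Section 7 removes the equivariance, using Perron–Frobenius theory as in [CL]. Section 8 proves Theorem C. Section 9 deduces Theorems A and B by mutations of the kind used in [Ku1, Ku2, Ue, Ra1].

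## 2. Markings

In an exceptional collection there are no morphisms from later objects to earlier ones. Objects of collections are taken up to shift. "Span" means generated triangulated subcategory. We write $\mathrm i=\sqrt{-1}$.

Call a finite set $\Sigma\subset\mathbb C$ *generic* if its points have distinct real parts. A *marking* of $\Sigma$ in a triangulated category is a full exceptional collection $(E_z)_{z\in\Sigma}$, ordered by increasing real part. When the points move, markings are transported by the following rule.

> When two points exchange their order, the lower point keeps its object, and the object of the upper point is mutated through it.

Mutations satisfy the braid relations [Bo]. Hence markings form a covering space of the space of all configurations of distinct points. A *continuous marking* of a family of configurations is a continuous lift to this covering.

There is also a periodic version. Let $\mathbb T=\mathbb G_m$ act on a smooth projective variety $X$. Put $\mathcal D(X)=D^b_{\mathbb T}(X)$, and let $\chi$ be the character of weight one. A marking of a finite set $\Sigma\subset\mathbb C/\mathbb Z$ is a full exceptional collection in $\mathcal D(X)$ indexed by the preimage $\widetilde\Sigma\subset\mathbb C$, with $E_{z+1}=E_z\chi$. The same rule again defines a covering space.

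We use three formal facts.

**(M1)** In the periodic case, the span of the objects below a horizontal line is constant as long as no point meets the line. The other objects form a full exceptional collection in the Verdier quotient by this span. Their images are unaffected by crossings with points below the line.

For the second assertion, note that in the quotient by one exceptional object $E$, morphisms from $F$ to $F'$ are given by the cone of
$$\operatorname{Hom}(E,F')\otimes\operatorname{Hom}(F,E)\to\operatorname{Hom}(F,F').$$
Now use induction and pass to the colimit.

**(M2)** In the finite case, the span of the objects to the right of a vertical line is constant as long as no point meets the line. These objects form a continuous marking in that span.

**(M3)** In the finite case, regard $E_z$ as attached to the vertical path from $-\mathrm i\infty$ to $z$. As in Picard–Lefschetz theory, the braid action then assigns an exceptional collection to every distinguished system of paths from $-\mathrm i\infty$ to $\Sigma$.

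Suppose $0\notin\Sigma$. Let $I\subset\mathbb R$ be an open interval of arguments, of length at most $2\pi$, whose boundary rays miss $\Sigma$. Take paths that run along a large circle from argument $-\pi/2$ to arguments in $I$, and then inside the sector to the points it contains. Here arguments are real numbers, not classes modulo $2\pi$. The span $\mathcal C(I)$ of the resulting objects has these properties.

1. It is constant when $\Sigma$ and $I$ vary continuously, subject to the conditions above.
2. Subdividing $I$ into $I_1<\dots<I_k$ gives $\mathcal C(I)=\langle\mathcal C(I_1),\dots,\mathcal C(I_k)\rangle$. If $I$ has length $2\pi$, then $\mathcal C(I)$ is the whole category.
3. Suppose that, for some $x>0$, all points with $\operatorname{Re}z>x$ have principal argument in $I$. Then their objects $E_z$ lie in $\mathcal C(I)$. They span it if the sector contains no other point.

## 3. Gluing along Schubert cells

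Let $G$ be semisimple and simply connected of rank $n$. Write $\alpha_i$ for the simple roots, $\omega_i$ for the fundamental weights, and $\mathsf W$ for the Weyl group. Put $\rho=\sum\omega_i$, $X=G/B$ and $N=|\mathsf W|$. We identify weights $\lambda$ with $G$-equivariant line bundles $L_\lambda$, so that dominant means nef. For $J\subset\{1,\dots,n\}$ let $\pi_J:X\to G/P_J$ be the projection, where $P_J$ has Weyl group $\mathsf W_J$.

Fix a generic one-parameter subgroup $\mathbb T$ of a maximal torus. At a fixed point $y$, let $\lambda_y$ be the weight of $L_\lambda$. We extend this notation linearly to complex $\lambda$. By genericity, $\rho$ has distinct weights at the fixed points of $X$, and $\rho-\omega_i$ has distinct weights at those of $G/P_i$.

Let $\pi:X\to Y$ be the identity or some $\pi_i$. Each fixed point $y\in Y$ has an invariant neighbourhood isomorphic to $T_yY$, over which $\pi$ is equivariantly a product with fibre $X_y$. Let $S_y$ be the Schubert cell, the linear subspace whose coordinates have negative weights. Its conormal weights are positive. Call their sum $\eta_y$.

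Write $y'\prec y$ if $y'\in\overline{S_y}\setminus S_y$. Sections of $L_\lambda$ on $S_y$ have weights at most $\lambda_y$. Therefore
$$\lambda_{y'}\le\lambda_y\qquad\text{for }y'\prec y\text{ and nef }\lambda\in\operatorname{Pic}Y. \tag{3.1}$$

Suppose that for each $y$ we are given $\Sigma_y\subset\mathbb C/\mathbb Z$ with a marking $(E^y_z)$ in $\mathcal D(X_y)$. Suppose also that $\Sigma=\bigsqcup\Sigma_y$ is generic. Let $\mathcal D^y_{\ge x}$ be the span of the $E_z^y$ with $\operatorname{Re}z\ge x$, and similarly for the other inequalities. Writing $F_y=F|_{X_y}$, define subcategories of $\mathcal D(X)$ by
$$\mathcal D_{\ge x}=\{F: F_y\in\mathcal D^y_{\ge x}\ \forall y\},\qquad
\mathcal D_{\le x}=\{F: F_y\chi^{-\eta_y}\in\mathcal D^y_{\le x}\ \forall y\},$$
and likewise with strict inequalities. In subscripts we write $z$ for $\operatorname{Re}z$.

**Lemma 3.1.** *There is a marking $(E_z)$ of $\Sigma$ in $\mathcal D(X)$ such that $\mathcal D_{\ge x}\cap\mathcal D_{\le x'}$ is spanned by the $E_z$ with $x\le\operatorname{Re}z\le x'$. For $z\in\widetilde\Sigma_y$, the object $E_z$ is supported over $\overline{S_y}$ and equals $\mathcal O_{S_y}\boxtimes E^y_z$ near $X_y$.*

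We call this the *glued marking*. For $\pi=\mathrm{id}$ it is a special case of [HL].

*Proof.* Let $F\in\mathcal D_{\ge x}$ and $F'\in\mathcal D_{\le x}$, and put $\mathcal H=\pi_*\mathcal Hom(F,F')$. By semiorthogonality on $X_y$, the fibre $\mathcal H|_y$ has weights at most $\eta_y$.

Compute $R\Gamma(Y,\mathcal H)$ by local cohomology along the cells. Let $\nu$ be the normal space of $S_y$ at $y$. The contribution of $S_y$ has a filtration with associated graded
$$\mathcal H|_y\otimes\mathcal O(S_y)\otimes\operatorname{Sym}\nu\otimes\det\nu\,[-\dim\nu].$$
The weight of $\det\nu$ is $-\eta_y$, and the two middle factors have negative weights apart from the constants. So the invariant part is
$$\operatorname{Hom}_{\mathcal D(X_y)}(F_y,F'_y\chi^{-\eta_y})[-\dim\nu]. \tag{3.2}$$
This vanishes unless $\widetilde\Sigma_y$ has a point of real part $x$, which happens for at most one $y$. It also vanishes if $F'\in\mathcal D_{<x}$. Thus $\operatorname{Hom}(\mathcal D_{\ge x},\mathcal D_{<x})=0$.

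Suppose that $E_z\in\mathcal D_{\ge z}\cap\mathcal D_{\le z}$ has the stated form near $X_y$. Then
$$(E_z)_y=\bigoplus_k E_z^y\otimes\Lambda^k\nu^*[k].$$
By (3.2), $E_z$ is exceptional. Also by (3.2), an object $F\in\mathcal D_{\ge z}$ lies in $\mathcal D_{>z}$ if and only if $\operatorname{Hom}(F,E_z)=0$. Dually, an object $F\in\mathcal D_{\le z}$ lies in $\mathcal D_{<z}$ if and only if $\operatorname{Hom}(E_z,F)=0$. Hence right mutation through $E_z$ maps $\mathcal D_{\ge z}$ to $\mathcal D_{>z}$, and left mutation maps $\mathcal D_{\le z}$ to $\mathcal D_{<z}$.

We now construct $E_z$ by induction on $\dim S_y$. Extend $\mathcal O_{S_y}\boxtimes E_z^y$ to any object $F$ supported over $\overline{S_y}$. It satisfies the required conditions except possibly at points $y'\prec y$. Like every object, it lies in $\mathcal D_{\ge x}\cap\mathcal D_{\le x'}$ for some $x,x'$.

Finitely many right mutations, through objects $E_{z'}$ that belong to points $y'\prec y$ and lie to the left of $z$, bring $F$ into $\mathcal D_{\ge z}$. Finitely many left mutations through such objects to the right of $z$ then bring it into $\mathcal D_{\le z}$, without leaving $\mathcal D_{\ge z}$. The result is $E_z$.

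Finally, let $F\in\mathcal D_{\ge x}\cap\mathcal D_{\le x'}$. Right mutations through the $E_z$ in this range bring it into $\mathcal D_{>x'}\cap\mathcal D_{\le x'}=0$. So $F$ lies in their span. ∎

Now let the sets $\Sigma_y$ move, with continuous markings. When two points cross, Lemma 3.1 shows that the span of their two objects is unchanged, and so are the objects of all points not involved. The glued marking therefore obeys the transport rule provided that the lower point keeps its object.

**Lemma 3.2.** *Suppose $z\in\widetilde\Sigma_y$ passes below $z'\in\widetilde\Sigma_{y'}$. Then $E_z$ is unchanged in each of the following cases.*

1. *The relation $y'\prec y$ does not hold.*
2. *For some line bundle $L_0$ on $X$, each $\Sigma_{y''}$ has a distinguished point whose objects are the twists of $L_0|_{X_{y''}}$ by characters. The point $z$ is distinguished and $z'$ is not.*

*In case 2, the objects at the distinguished points span $L_0\otimes\pi^*\mathcal D(Y)$.*

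*Proof.* In case 1, the old object $E_z$ still lies in $\mathcal D_{\ge z}\cap\mathcal D_{\le z}$ after the crossing. If $y'\ne y$, this is because it vanishes on $X_{y'}$. If $y'=y$, it is because $E^y_z$ is unchanged.

In case 2, apply Lemma 3.1 to the identity of $Y$ and the distinguished points. This gives a full collection $(E^Y_z)$ on $Y$. The object $L_0\otimes\pi^*E_z^Y$ is exceptional and lies in $\mathcal D_{\ge z}\cap\mathcal D_{\le z}$, so it equals $E_z$. It depends only on the distinguished points. ∎

## 4. The projective line

Let $\mathbb T$ act on $\mathbb P^1$ with cotangent weight $m>0$ at $p$ and $-m$ at $p'$. For $z^\pm\in\mathbb C$ put $v=z^+-z^-$, and define
$$K(v)=\begin{cases}\mathcal O(p)\chi^m&\operatorname{Re}v<-m,\\ \mathcal O_p&-m<\operatorname{Re}v<0,\\ \mathcal O(-p)&0<\operatorname{Re}v.\end{cases}$$
Attach $\mathcal O$ to $z^+$ and $K(v)$ to $z^-$. In the middle range this is the marking glued from the two fixed points, with the trivial character placed at $z^-$ for $p$ and at $z^+$ for $p'$.

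At $\operatorname{Re}v=0$ and $\operatorname{Re}v=-m$, the object $K(v)$ changes by mutation through $\mathcal O$ and $\mathcal O\chi^m$ respectively. At all other crossings the two objects are mutually orthogonal. So we have a continuous marking for all $v\notin\mathbb Z$ outside the two rays $\{-m,0\}+\mathrm i\mathbb R_{\ge0}$.

Twisting gives, for each $k\in\mathbb Z$, the marking
$$z^+\mapsto\mathcal O(-kp),\qquad z^-\mapsto K(v-km)\otimes\mathcal O(-kp)\chi^{-km}. \tag{4.1}$$
It is continuous for $v\notin\mathbb Z$ such that $v-km$ avoids the same two rays.

Throughout the paper, $\zeta=e^{\pi\mathrm i\tau}$. The zeros of $m^2+4\zeta^2$ are the points $b_k=k+\frac12+\frac1{\pi\mathrm i}\log\frac m2$. Cut the $\tau$-plane downwards from each $b_k$. Using the principal square root, set
$$v_m(\tau)=\int_{b_0}^\tau\sqrt{m^2+4e^{2\pi\mathrm is}}\,ds .$$
Then $v_m(\tau+1)=v_m(\tau)+m$. As $\operatorname{Im}\tau\to+\infty$ we have
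$$v_m(\tau)=m\tau+\kappa(m)+o(1)$$
for a constant $\kappa(m)$. Continuation around $b_k$ sends $v_m$ to $2km-v_m$. So the unordered pair $\{\pm v_m/2\}\subset\mathbb C/\mathbb Z$ is well defined for all $\tau$.

**Lemma 4.1.** *Take $z^\pm=\pm v_m(\tau)/2$ and use (4.1) on the strip $|\operatorname{Re}\tau-k|\le\frac12$. This defines a continuous marking for all $\tau$ with $v_m(\tau)\notin\mathbb Z$. For $\operatorname{Im}\tau\gg0$ it is the marking glued from the fixed points.*

*Proof.* By periodicity, consider $k=0$. Inside the strip $\operatorname{Re}v_m'>0$, so $v_m$ is injective on it. The boundary rays above the branch points map to $\{-m,0\}+\mathrm i\mathbb R_{\ge0}$. Those below map to $(-\infty,-m]$ and $[0,\infty)$. Hence the interior maps into
$$\{-m<\operatorname{Re}v<0\}\cup\{\operatorname{Im}v<0\},$$
where (4.1) is continuous.

It remains to cross the line $\operatorname{Re}\tau=\frac12$. Above $b_0$, the lower point $z^-$ keeps $\mathcal O_p$, and $\mathcal O$ mutates to $\mathcal O(-p)$, as required. Below $b_0$, the labels $z^\pm$ are exchanged. Both formulas attach $\mathcal O$ to the right-hand point and $\mathcal O(-p)$ to the left-hand point. ∎

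Fix $\delta>0$. On the $k$-th strip, for $|\zeta|\geq\delta$, integration gives
$$v_m=km+\frac{2(-1)^k\zeta}{\pi\mathrm i}+O(1),\qquad \operatorname{Im}v_m=-\frac2\pi|\operatorname{Re}\zeta|+O(1). \tag{4.2}$$

## 5. The quantum Chevalley matrices

Let $t=\sum t_j\omega_j\in\operatorname{Pic}(X)\otimes\mathbb C=\mathbb C^n$. Put $q_j=e^{2\pi\mathrm it_j}$ and $q^\beta=e^{2\pi\mathrm i\langle t,\beta^\vee\rangle}$. For a positive root $\beta$, call $w\to ws_\beta$

* a *classical arrow* if $\ell(ws_\beta)=\ell(w)+1$;
* a *quantum arrow* if $\ell(ws_\beta)=\ell(w)+1-\langle2\rho,\beta^\vee\rangle$.

On the vector space with basis $(e_w)_{w\in\mathsf W}$ define
$$A^0_\lambda(t)e_w=\sum_{\rm classical}\langle\lambda,\beta^\vee\rangle e_{ws_\beta}+\sum_{\rm quantum}\langle\lambda,\beta^\vee\rangle q^\beta e_{ws_\beta},\qquad A_\lambda=A^0_\lambda+\operatorname{diag}(\lambda_w).$$

We use two known results.

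* By the equivariant quantum Chevalley formula [Mi], $A_\lambda$ is multiplication by $c_1^{\mathbb T}(L_\lambda)$, with the equivariant parameter specialised. Likewise $A^0_\lambda$ is non-equivariant quantum multiplication. So the $A_\lambda$ commute with each other, and so do the $A_\lambda^0$.
* The small quantum cohomology ring of $X$ is generated over $\mathbb C[q]$ by divisors. Its spectrum is irreducible and generically reduced [Kim, Ko].

A joint eigenvalue $\lambda\mapsto\sigma_\lambda$ of either family defines a one-form $\sigma=\sum\sigma_{\omega_j}dt_j$. Where the joint eigenvalue is simple, **this form is closed**. Indeed $\partial_i\sigma_{\omega_j}=\operatorname{tr}(\Pi\,\partial_iA_{\omega_j})$, where $\Pi$ is the eigenprojector, and $\partial_iA_{\omega_j}$ is symmetric in $i,j$. The same holds for $A^0$.

Conjugating by $\operatorname{diag}(\zeta^{\ell(w)})$ gives
$$A_\lambda(t+\tau\rho)\sim\zeta A^0_\lambda(t)+\operatorname{diag}(\lambda_w),\qquad A^0_\lambda(t+\tau\rho)\sim\zeta A^0_\lambda(t). \tag{5.1}$$

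**Lemma 5.1.** *For generic $t$, the eigenvalues of $A^0_\rho(t)$ are simple and no three are collinear. Monodromy in $q$ permutes them transitively.*

*Proof.* Let $\sigma$ be a joint eigenvalue of $A^0$ and put $u=\sigma_\rho$. Closedness and (5.1) give $du=\pi\mathrm i\,\sigma$. So distinct sheets of the spectrum give distinct functions $u$. Transitivity follows from irreducibility.

The finite monodromy group acts linearly on the span of the branches $u$. They all have the same length for an invariant Hermitian norm, so no three of them lie on a real line. Hence, for three distinct branches, the ratio $(u_a-u_c)/(u_b-u_c)$ is never a real constant. ∎

We also need a parabolic version of (5.1). Let $\rho_J$ be half the sum of the positive roots of $\mathsf W_J$. Let $\ell^J(w)$ be the minimal length in the coset $w\mathsf W_J$. Consider points
$$t=t'+\tau\rho_J,\qquad t'=\sum_{j\notin J}t'_j\omega_j,\qquad Q_j=e^{2\pi\mathrm it'_j}.$$
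Let $A^J_\lambda$ be the matrix $A^0_\lambda$ for the root system of $\mathsf W_J$, evaluated at $q=1$.

**Lemma 5.2.** *After conjugation by $\operatorname{diag}(\zeta^{\ell(w)-\ell^J(w)})$,*
$$A^0_\lambda(t)=\zeta\,(1\otimes A_\lambda^J)+R_\lambda(Q,\zeta^{-1}),$$
*where $R_\lambda$ is polynomial. An arrow $w\to w'=ws_\beta$ carries the power*
$$\zeta^{\,1-d+\ell^J(w)-\ell^J(w')}, \tag{5.2}$$
*where $d=0$ for a classical arrow and $d=\langle2\rho-2\rho_J,\beta^\vee\rangle$ for a quantum arrow.*

*Proof.* Formula (5.2) follows from the length conditions. Arrows inside a coset have exponent $1$ and give the first term. We show that all other exponents are at most $0$.

A classical arrow between different cosets increases $\ell^J$, which settles that case.

For a quantum arrow between different cosets, $d$ is the anticanonical degree of the torus-invariant curve that joins them in $G/P_J$. On this curve the tangent bundle splits equivariantly into line bundles of nonnegative degree, one of which has degree at least $2$. So at most $d-1$ summands have different weights at the two ends. Since $\ell^J$ counts the tangent weights that are positive roots, $\ell^J(w)-\ell^J(w')\le d-1$. ∎

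## 6. An equivariant marking over the whole parameter space

**Lemma 6.1.** *Let $U=\mathbb R^n+\mathrm i\Omega$, where $\Omega$ is open and connected with convex hull $\mathbb R^n$. Every holomorphic function on $U$ extends to $\mathbb C^n$. If $\Xi\subset\mathbb C^n$ is an analytic hypersurface and $\mathcal V\to\mathbb C^n\setminus\Xi$ is a covering, then every section over $U\setminus\Xi$ extends to $\mathbb C^n\setminus\Xi$.*

*Proof.* The first assertion is Bochner's tube theorem [Hö, Theorem 2.5.10].

A theorem of Grauert–Remmert ([GR]; see [JP, §3.4]) states the following. If $\widehat U$ is the envelope of holomorphy of $U$ and $\Xi\subset\widehat U$ is analytic of pure codimension one, then $\widehat U\setminus\Xi$ is the envelope of holomorphy of $U\setminus\Xi$. So holomorphic functions on $U\setminus\Xi$ extend to $\mathbb C^n\setminus\Xi$.

We may assume that $\mathcal V$ is connected. As a covering of a Stein manifold it is Stein [St], so it is a closed submanifold of some $\mathbb C^k$. Extend the coordinates of the section. By the identity theorem the extension takes values in $\mathcal V$ and is a section. ∎

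**Proposition 6.2.** *There is a holomorphic map $\Sigma:\mathbb C^n\to\operatorname{Sym}^N(\mathbb C/\mathbb Z)$ whose points are distinct outside a hypersurface $\Xi$. Over $\mathbb C^n\setminus\Xi$ it has a continuous marking in $\mathcal D(X)$, and the following hold.*

1. *The differentials $dz$, for $z\in\Sigma(t)$, are the joint eigenvalues of the $A_\lambda(t)$.*
2. *For $\lambda\in\operatorname{Pic}X$ we have $\Sigma(t+\lambda)=\Sigma(t)$, and the marking at $t+\lambda$ is the marking at $t$ tensored with $L_\lambda^{-1}$.*
3. *Let $J=\{i\}$, and fix $t'$ with all $Q_j$ sufficiently small. For $t$ near $t'+\tau\rho_J$ with $\zeta\gg0$ real, the lowest $N/2$ points satisfy $\partial_\rho z=\zeta+O(1)$, and their objects span $\pi_i^*\mathcal D(G/P_i)$.*

*Proof.* We construct the data on $n+1$ tube domains and then apply Lemma 6.1.

**Step 1: the region $U_0=\{|q_j|<\varepsilon_0\text{ for all }j\}$.** At $q=0$ the matrix $A_\rho$ is triangular with distinct eigenvalues. So for small $\varepsilon_0$ the joint eigenvalues $\sigma^p$ are holomorphic in $q$, and they are indexed by the fixed points $p\in X$.

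On $q_j=0$ the matrix $A_{\omega_j}$ is triangular, so $\sigma^p_{\omega_j}-(\omega_j)_p$ is divisible by $q_j$. Hence $\sigma^p$ has a primitive
$$z_p=t_p+c_p+O(q),\qquad c_p=\sum\kappa(m).$$
Here $t_p$ is the weight of $t$ at $p$, the error term is holomorphic in $q$, and the sum runs over the negative weights $-m$ of $T_p^*X$.

Attach the character $\chi^k$ to $z_p+k$, and glue with $\pi=\mathrm{id}$. By (3.1), for small $\varepsilon_0$ we have $\operatorname{Im}z_{p'}<\operatorname{Im}z_p$ whenever $p'\prec p$. By Lemma 3.2(1), the glued marking is continuous on the open set of all configurations satisfying these inequalities.

Properties 1 and 2 hold on $U_0$. For property 2, note that $z_p(t+\lambda)=z_p(t)+\lambda_p$.

**Step 2: the configuration on $U_i$.** Take $J=\{i\}$ and $Y=G/P_i$, so that $t=t'+\tau\alpha_i/2$ and $q_i=\zeta^2$. Fix $\delta<\frac12$ with $\delta^2<\varepsilon_0$. For small $\varepsilon$, put
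$$U_i=\{|\zeta|>\delta,\ |Q_j|<\varepsilon\ (j\ne i)\}.$$
For now we work in the coordinates $(\tau,Q)$ and allow $Q_j=0$.

By Lemma 5.2, the conjugated matrices $A_{\omega_j}$ for $j\neq i$ and $\zeta^{-1}A_{\alpha_i/2}$ are polynomial in $(Q,\zeta^{-1})$. At $Q=0$ they are block triangular, with $2\times2$ blocks indexed by the fixed points $y\in Y$. On block $y$, the matrix $A_{\omega_j}$ is the scalar $(\omega_j)_y$, and $A_{\alpha_i/2}$ has eigenvalues $\pm\frac12\sqrt{m^2+4\zeta^2}$. Here $\pm m$ are the cotangent weights of $X_y\cong\mathbb P^1$.

The scalars $(\rho-\omega_i)_y$ are distinct. So for small $\varepsilon$, uniformly in $|\zeta^{-1}|\le\delta^{-1}$, the space splits holomorphically into invariant planes indexed by $y$. On plane $y$, the discriminant $\Delta$ of $A_{\alpha_i/2}$ satisfies
$$\zeta^{-2}\Delta=4+m^2\zeta^{-2}+O(Q).$$
Its zeros in $\tau$ are therefore simple and depend holomorphically on $Q$. The double cover defined by $\sqrt\Delta$ is smooth, and it retracts onto its part over $Q=0$.

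On this cover the joint eigenvalue $\sigma$ is a closed holomorphic form. As in Step 1, $\sigma-dt'_y$ is regular along each $Q_j=0$. At $Q=0$ it has the primitive $\pm v_m/2$, which is single-valued modulo $\mathbb Z$. So it has a primitive $g$ on the whole cover, single-valued modulo $\mathbb Z$ and extending this one. Call its two values $g^\pm$.

Let $p,p'$ be the fixed points of $X_y$, named as in Section 4. Their cotangent weights differ only in the fibre direction, so $c_{p'}-c_p=\kappa(m)$. Put
$$z_y^\pm=t'_y+\tfrac12(c_p+c_{p'})+g^\pm,\qquad \Sigma_y=\{z_y^+,z_y^-\}.$$
On $U_0\cap U_i$ these functions equal $z_{p'}$ and $z_p$, since they have the same differentials and the same asymptotic constants.

Fix a large $\varrho$. For $|\zeta|\ge\varrho$, the eigenvalues $\sigma_{\omega_j}$ with $j\ne i$ are holomorphic in $(Q,\zeta^{-1})$, including at $\zeta^{-1}=0$. So $g^\pm=\pm v_m/2+O(Q)$ uniformly there. With (4.2), this gives on all of $U_i$
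$$\operatorname{Im}z_y^\pm=\operatorname{Im}t'_y\mp\tfrac1\pi|\operatorname{Re}\zeta|+O(1). \tag{6.1}$$
The bound on the error does not grow when $\varepsilon$ is decreased.

**Step 3: the marking on $U_i$.** We first extend the marking of Lemma 4.1 from $Q=0$ to small $Q$.

Near any point of $Q=0$, the collision locus $\{g^+-g^-\in\mathbb Z\}$ is empty or is a smooth hypersurface transverse to $Q=0$. Where $\Delta\ne0$, this holds because $\partial_\tau(g^+-g^-)=\sqrt\Delta$. Where $\Delta=0$, the same formula shows that $g^+-g^-$ is an integer plus $\Delta^{3/2}$ times a unit, so the locus is $\{\Delta=0\}$.

Thus the complement of the collision locus retracts locally onto its part in $Q=0$. The marking therefore extends uniquely to a neighbourhood of $Q=0$. By compactness modulo $\tau\mapsto\tau+2$, this neighbourhood contains the region $|\zeta|\le2\varrho$ once $\varepsilon$ is small.

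For $|\zeta|\ge\varrho$, formulas (4.1) themselves give the extension. By (4.2), the value $g^+-g^--km$ stays away from the excluded rays on the $k$-th strip, and the formulas for adjacent strips still agree along their common boundary. We thus have a continuous marking of each $\Sigma_y$ in $\mathcal D(X_y)$.

Now glue with $\pi=\pi_i$. If $y'\prec y$, then (3.1) gives
$$\operatorname{Im}(t'_y-t'_{y'})\ge\tfrac1{2\pi}\log\varepsilon^{-1}.$$
Take $\varepsilon$ small. By (6.1), every point of $\Sigma_y$ is then strictly above every point of $\Sigma_{y'}$, except possibly for the pair $z_y^+$, $z_{y'}^-$ when $|\zeta|>2\varrho$.

In that range, on the $k$-th strip, all the points $z^+$ carry character twists of $L_{\omega_i}^{-k}$. This remains true for nearby configurations. So Lemma 3.2 applies to every crossing, and the glued marking is continuous.

The last assertion of Lemma 3.2, together with (6.1) and Lemma 5.2, gives property 3. On $U_0\cap U_i$, the fibre markings are themselves glued from fixed points. So the two constructions have the same subcategories $\mathcal D_{\ge x}$, and they agree.

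**Step 4: extension.** Each $U_0\cap U_i$ is nonempty and convex. For small $\varepsilon$ the sets $U_1,\dots,U_n$ are pairwise disjoint, because $|q_j|<\varepsilon\delta^{-3}$ on $U_i$ for $j\ne i$. So the data are defined on the connected tube $U=U_0\cup\dots\cup U_n$.

The base of $U$ contains rays in all the directions $\omega_j$ and $-\alpha_i$. These directions positively span $\mathbb R^n$, since $\rho$ is a strictly positive combination both of the $\omega_j$ and of the $\alpha_i$. Thus Lemma 6.1 applies.

The coefficients of $\prod_{z\in\Sigma(t)}(T-e^{2\pi\mathrm iz})$ extend to entire functions, and so does the inverse of the constant term. This extends $\Sigma$ to $\mathbb C^n$. Its discriminant $\Xi$ is a proper analytic subset by Step 1. Pull back the covering of markings to $\mathbb C^n\setminus\Xi$. By Lemma 6.1, our section extends. Properties 1 and 2 persist by analytic continuation. ∎

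## 7. Removing the equivariance

Order the eigenvalues of $A_\rho^0(t)$ so that $\operatorname{Re}u_1\ge\dots\ge\operatorname{Re}u_N$. Put
$$\Theta_k=\{t:\operatorname{Re}u_k>\operatorname{Re}u_{k+1}\},\qquad \Theta_0=\Theta_N=\mathbb C^n,\qquad N_J=N/|\mathsf W_J|.$$

Suppose that $q_j>0$ for $j\in J$ and $q_j=0$ otherwise. Then $A^0_\rho$ is block triangular with $N_J$ equal diagonal blocks. Each block is nonnegative. It is also irreducible, since there are arrows in both directions between $w$ and $ws_j$ for $j\in J$. By Perron–Frobenius, it has a simple eigenvalue of strictly largest real part.

Call $t$ *$J$-positive* if $t_j\in\mathrm i\mathbb R$ for $j\in J$, and $\operatorname{Im}t_j$ is sufficiently large for $j\notin J$. The bound is a continuous function of $(t_j)_{j\in J}$. The $J$-positive points form a connected subset of $\Theta_{N_J}$, stable under translation by $\operatorname{Pic}(G/P_J)$.

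**Theorem 7.1.** *Over the locus where it is simple, the spectrum of $A^0_\rho(t)$ has a continuous marking in $D(G/B)$ with the following properties.*

1. *Translating $t$ by $\lambda\in\operatorname{Pic}X$ tensors the marking with $L_\lambda^{-1}$.*
2. *Near a $J$-positive point, the $N_J$ rightmost objects span $\pi_J^*D(G/P_J)$.*

*Proof.* **Step 1: filtrations.** Suppose $A^0_\rho(t)$ has simple spectrum. By (5.1) and Proposition 6.2(1), for large $|\zeta|$ in a sector the points of $\Sigma(t+\tau\rho)$ have holomorphic lifts $z_a$ with
$$\frac{dz_a}{d\zeta}=\frac{u_a}{\pi\mathrm i}+O(\zeta^{-1}),\qquad z_a=\frac{\zeta u_a}{\pi\mathrm i}+O(\log|\zeta|), \tag{7.1}$$
locally uniformly in $t$. For real $\zeta\gg0$, a larger $\operatorname{Re}u_a$ thus means a lower point $z_a$.

For $t\in\Theta_k$, let $\mathcal D_k(t)\subset\mathcal D(X)$ be the span of the objects at the $k$ lowest points, for $\zeta\gg0$. By (M1) it is locally constant in $t$. A proper analytic subset does not locally disconnect $\Theta_k$, so $\mathcal D_k$ extends to a locally constant function on all of $\Theta_k$.

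**Step 2: positive points.** Let $\mathcal L_J$ be the value of $\mathcal D_{N_J}$ at $J$-positive points. We claim that $\mathcal L_{\{i\}}=\pi_i^*\mathcal D(G/P_i)$.

Take a generic point $t^1$ as in Proposition 6.2(3), with large parameter $\zeta_1$. Follow the ray $t^1+\tau\rho$ with $\zeta\ge1$ real. By genericity it misses $\Xi$. By (5.1) and Lemma 5.2, along the whole ray
$$\frac{dz}{d\zeta}=\frac{\pm\zeta_1+O(1)}{\pi\mathrm i}.$$
So the lower half of the points keeps moving down, and the upper half keeps moving up. Hence $\mathcal D_{N/2}(t^1)=\pi_i^*\mathcal D(G/P_i)$. Translating $t^1$ along $\mathrm i\mathbb R\rho$ only rescales the spectrum of $A^0_\rho$, and it brings $t^1$ near an $\{i\}$-positive point. This proves the claim.

If $J'\subset J$, some point is both $J$-positive and $J'$-positive. So $\mathcal L_J\subset\mathcal L_{J'}$, and therefore
$$\mathcal L_J\subset\bigcap_{i\in J}\pi_i^*\mathcal D(G/P_i)=\pi_J^*\mathcal D(G/P_J). \tag{7.2}$$
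The equality holds because, by the Bott–Samelson resolution, $\pi_J^*\pi_{J*}$ is a composite of the functors $\pi_i^*\pi_{i*}$ with $i\in J$. Taking $J=\{1,\dots,n\}$, we find that $\mathcal D_1(t)$ is spanned by the objects $\mathcal O_X\chi^k$ when $t$ is purely imaginary.

**Step 3: walls.** Suppose the spectrum at $t$ is simple, and that some vertical line contains exactly two eigenvalues $u_a,u_b$, in positions $k,k+1$. Say $\operatorname{Im}u_a<\operatorname{Im}u_b$, and put $\mathcal Q=\mathcal D_{k+1}/\mathcal D_{k-1}$.

Let $\zeta$ be large, in a thin sector around the positive axis. By (7.1), the points $z_a,z_b$ lie in a horizontal strip containing no other points modulo $\mathbb Z$. Their difference
$$v=z_b-z_a=c\zeta+O(\log|\zeta|),\qquad c>0,$$
serves as a coordinate. By (M1), their objects give a full exceptional collection in $\mathcal Q$.

For $\operatorname{Im}v>0$ the point $z_a$ is the lower one, so its object $E_a\in\mathcal Q$ is constant on this region. Likewise the object $E_b$ of $z_b$ is constant on the region $\operatorname{Im}v<0$.

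At a real non-integral $v$ the two points are not crossing. So the collection there consists of the twists of $E_a$ and $E_b$. Thus $\operatorname{Hom}_{\mathcal Q}(E_b\chi^l,E_a)=0$ whenever $v+l>0$. Since $v$ can be arbitrarily large, this holds for every $l$.

Let $\mathcal Q_a$ and $\mathcal Q_b$ be the spans of the twists of $E_a$ and of $E_b$. We have shown that
$$\mathcal Q=\langle\mathcal Q_a,\mathcal Q_b\rangle . \tag{7.3}$$
Changing $\arg\zeta$ rotates the spectrum and so crosses the wall. Hence $\mathcal D_k/\mathcal D_{k-1}$ is $\mathcal Q_a$ on the side where $\operatorname{Re}u_a>\operatorname{Re}u_b$, and $\mathcal Q_b$ on the other side.

**Step 4: exceptional objects.** By (7.3), the subquotient attached to an eigenvalue is preserved across such walls, up to an equivalence commuting with $\chi$. By Lemma 5.1, any eigenvalue can be continued to the rightmost eigenvalue near a point of $\mathrm i\mathbb R^n+\operatorname{Pic}X$, along a path that meets only such walls. Step 2 now shows that every $\mathcal D_k/\mathcal D_{k-1}$ is spanned by the twists of one exceptional object, and that these twists are mutually orthogonal.

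Assume the real parts are distinct. By induction on $k$, the subcategory $\mathcal D_{k-1}$ is admissible. So $\mathcal D_k\cap\mathcal D_{k-1}^\perp\simeq\mathcal D_k/\mathcal D_{k-1}$ is spanned by the twists of an object $F_k$ that is exceptional in $D(X)$. It follows that $\mathcal D_k$ is admissible too.

Thus $(F_N,\dots,F_1)$ is an exceptional collection in $D(X)$. It is full, since its span contains all line bundles. Attach $F_k$ to $u_k$.

At a wall, (7.3) shows that the lower eigenvalue $u_a$ carries the generator of $\mathcal Q_a=\mathcal Q_b^\perp$ on both sides. This is the transport rule, so the marking is continuous. Property 1 follows from Proposition 6.2(2).

For property 2, the span in question is admissible. It lies in $\pi_J^*D(G/P_J)$ by (7.2), and it contains $\mathcal O_X$. By property 1 it is stable under $\operatorname{Pic}(G/P_J)$. Powers of an ample line bundle generate $D(G/P_J)$ up to direct summands, so equality holds. ∎

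## 8. Proof of Theorem C

Write $W=G/P_J$, where $J$ omits two nodes, labelled $+$ and $-$. Put $J_\pm=J\cup\{\pm\}$ and $Y_\pm=G/P_{J_\pm}$. The bundle $L$ has weight $\theta=\omega_++\omega_-$, and $2\rho-2\rho_J=r\theta$. We identify $D(W)$ with $\pi_J^*D(W)$.

### The limiting spectrum

Consider $t=t'+\tau\rho_J$ with $\zeta\gg0$ real, and $Q=(Q_+,Q_-)$. Let $\mu$ be the Perron–Frobenius eigenvalue of $A^J_\rho$. Its eigenprojector $\Pi$ has positive entries. Let $\bar R(Q)$ be the compression of $R_\rho(Q,0)$ by $1\otimes\Pi$. It is a matrix indexed by $\mathsf W/\mathsf W_J$.

By Lemma 5.2 and first-order perturbation theory, the $N_J$ rightmost eigenvalues of $A^0_\rho(t)$ are
$$\zeta\mu+\operatorname{Spec}\bar R(Q)+o(1), \tag{8.1}$$
uniformly for bounded $Q$.

Each arrow with exponent zero in (5.2) contributes to $\bar R$ a monomial with positive coefficient. If the monomial is $Q_+^aQ_-^b$, then the arrow changes $\ell^J$ by $1-r(a+b)$. Hence
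$$\operatorname{Spec}\bar R(c^rQ)=c\cdot\operatorname{Spec}\bar R(Q)\qquad(c\in\mathbb C^*). \tag{8.2}$$

At $Q=(1,0)$, the matrix $\bar R$ is block triangular with $N_{J_+}$ equal diagonal blocks. Each block is indexed by $\mathsf W_{J_+}/\mathsf W_J$, which we identify with $\{0,\dots,r-1\}$ by length. Its only possible nonzero entries are $k\to k+1$ and $r-1\to0$. We check that they are all positive.

The entries $k\to k+1$ come from Bruhat covers between minimal coset representatives. For the remaining entry, the simple factor of the Levi subgroup that acts on the fibre $\mathbb P^{r-1}$ has type $A_{r-1}$ or $C_{r/2}$. Number its nodes starting from the marked one.

* In type $A_{r-1}$, use the quantum arrow $s_{r-1}\cdots s_1\to s_{r-1}\cdots s_2$.
* In type $C_{r/2}$, let $\beta$ be the highest root. Then $\ell(s_\beta)=r-1$ and $\langle2\rho,\beta^\vee\rangle=r$, so $s_\beta\to1$ is a quantum arrow.

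It follows that
$$\operatorname{Spec}\bar R(1,0)=\{c_0e^{2\pi\mathrm ik/r}:0\le k<r\},\qquad c_0>0, \tag{8.3}$$
and each eigenvalue has multiplicity $N_{J_+}$. The analogous statement holds at $(0,1)$. In particular $\det\bar R\not\equiv0$.

For $Q_\pm>0$, the graph of $\bar R(Q)$ contains these cycles for both projections. Since $\mathsf W_{J_+}$ and $\mathsf W_{J_-}$ generate $\mathsf W$, the matrix is irreducible. So it has a simple, positive, strictly rightmost eigenvalue.

### A path between the two projections

For small $\epsilon>0$, join $Q=(1,\epsilon)$ to $Q=(\epsilon,1)$ by a path with $t'$ purely imaginary. Perturb the path slightly, fixing its ends, so that it avoids the complex hypersurface $\det\bar R=0$. Along the new path, $\bar R$ still has a simple, strictly rightmost eigenvalue, with argument close to $0$.

By compactness and (8.2), we can cut the path into finitely many segments and choose an angle $\varphi$ close to $-\pi/r$ for each, so that the rays of arguments $\varphi+2\pi k/r$ miss $\operatorname{Spec}\bar R$ along that segment. Having made these choices, fix $\zeta$ sufficiently large.

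For $t'$ in a fixed compact set, the point $t-\tau\rho=t'-\tau(\rho-\rho_J)$ is $J$-positive. Its spectrum is a positive multiple of the spectrum at $t$. By Theorem 7.1 and (M2), the points (8.1) therefore carry a marking in $D(W)$.

Translate these points by $-\zeta\mu$, and let $\mathcal C(t',I)$ be the sector categories of (M3). If the spectrum at $t$ is not simple, use a nearby generic point. The result does not depend on that point, by (M3)(1) and because the non-simple locus does not disconnect locally.

Move $t'$ to $t'+s\theta$ and $I$ to $I+2\pi s/r$, for $0\le s\le1$. By (8.1) and (8.2), no point meets the boundary of the sector. Together with Theorem 7.1(1), this gives
$$\mathcal C(t',I+2\pi/r)=\mathcal C(t',I)\otimes L . \tag{8.4}$$
By (M3), the category
$$\mathcal B=\mathcal C\big(t',(\varphi,\varphi+2\pi/r)\big)$$
is therefore a Lefschetz centre, and it is constant along each segment.

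It contains $\mathcal O_W$ by (M3)(3). Indeed, the rightmost object is $\mathcal O_W$ at the start of the path by Theorem 7.1(2), and its eigenvalue stays strictly rightmost.

Where two segments meet, suppose their angles are $\varphi<\varphi'$. Put
$$\mathcal A=\mathcal C(t',(\varphi,\varphi')),\qquad \mathcal A'=\mathcal C(t',(\varphi',\varphi+2\pi/r)).$$
By (8.4), the two centres are $\langle\mathcal A,\mathcal A'\rangle$ and $\langle\mathcal A',\mathcal A(1)\rangle$. They differ by an elementary move.

At the start of the path, (8.3) and (M3)(3) show that $\mathcal B$ is spanned by the $N_{J_+}$ rightmost objects. Now let $Q_-\to0$ with $\zeta$ fixed. By the uniformity in (8.1), the point $t$ stays in $\Theta_{N_{J_+}}$, and it becomes $J_+$-positive. So $\mathcal B=p_+^*D(Y_+)$ by Theorem 7.1(2). In the same way, $\mathcal B=p_-^*D(Y_-)$ at the end of the path. ∎

## 9. Proofs of Theorems A and B

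### Proof of Theorem A

Let $j:E\to\widetilde V$ be the inclusion and $\psi:E\to M$ the projection. The bundle $\mathcal O(-E)|_E$ restricts to $L$ on the fibres of $\psi$. We also denote its twists by $(k)$.

We first pass from $W$ to the family $E$. Since $H^1(W,T_W)=0$, the family is étale-locally trivial. By [De], its structure group is the adjoint group of $G$, because in Kanemitsu's list no nontrivial diagram automorphism fixes both marked nodes.

Every exceptional object $F$ on $W$ is $G$-equivariant [Po, Lemma 2.2], and the centre of $G$ acts on it by a character. It therefore defines a perfect complex $\widetilde F$ on $E$, twisted by a Brauer class from $M$. The functors
$$\psi^*\psi_*\mathcal Hom(\widetilde F,-)\otimes\widetilde F,\qquad \psi^*\big(\psi_*\mathcal Hom(-,\widetilde F)\big)^\vee\otimes\widetilde F$$
are untwisted, and they commute with restriction to fibres. So the usual mutation formulas work relative to $M$.

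In particular, if $\mathcal A\subset D(W)$ is spanned by an exceptional collection, then
$$\mathcal A_M=\{F\in D(E):F|_{\psi^{-1}(x)}\in\mathcal A\text{ for all }x\in M\}$$
is admissible. This construction preserves semiorthogonal decompositions into such subcategories.

For a Lefschetz centre $\mathcal B$, put
$$\mathcal K_{\mathcal B}=\{F\in D(\widetilde V):j^*F\in\mathcal B_M\}.$$
By Orlov's blow-up formula [Or1], $\mathcal K_{\mathcal B}=\phi_\pm^*D(V_\pm)$ when $\mathcal B=p_\pm^*D(Y_\pm)$. By Theorem C, it suffices to compare $\mathcal B=\langle\mathcal A,\mathcal A'\rangle$ with $\mathcal B'=\langle\mathcal A',\mathcal A(1)\rangle$.

Consider the category
$$\mathcal M=\{F\in D(\widetilde V):j^*F\in\langle\mathcal A,\mathcal A',\mathcal A(1)\rangle_M\}.$$
For $a\in\mathcal A_M$ there is a triangle $a(1)[1]\to j^*j_*a\to a$. It shows that $j_*a\in\mathcal M$. Since $\operatorname{Hom}(\mathcal A(1)_M,\mathcal A_M)=0$, it also shows that $j_*$ is fully faithful on $\mathcal A_M$. This functor has both adjoints, and
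$$\operatorname{Hom}(F,j_*a)=\operatorname{Hom}(j^*F,a),\qquad \operatorname{Hom}(j_*a,F)=\operatorname{Hom}(a(1),j^*F)[-1].$$
These formulas identify the two orthogonals of its image:
$$\mathcal M=\langle\mathcal K_{\mathcal B},\,j_*\mathcal A_M\rangle=\langle j_*\mathcal A_M,\,\mathcal K_{\mathcal B'}\rangle .$$
So mutation through $j_*\mathcal A_M$ is an equivalence $\mathcal K_{\mathcal B}\simeq\mathcal K_{\mathcal B'}$. Composing along the chain gives $\Phi$.

Finally, let $f=f_+\phi_+=f_-\phi_-$. It contracts the fibres of both projections of $E$, so $f|_E$ factors through $\psi$. We have $\mathcal O_W\in\mathcal B\cap\mathcal B'=\mathcal A'$, and hence $\psi_*\mathcal A_M=0$. Thus $f_*$ kills $j_*\mathcal A_M$, and it turns the natural transformation between the identity and each mutation into an isomorphism. This gives $f_{+*}\simeq f_{-*}\circ\Phi$. ∎

### Proof of Theorem B

Let $H\subset W$ be the smooth divisor of $s$, so that $\omega_H=L^{1-r}|_H$. For any Lefschetz centre $\mathcal B$, the Koszul sequence of $H$ shows that $\mathcal B(1),\dots,\mathcal B(r-1)$ restrict fully faithfully to a semiorthogonal sequence on $H$. Write
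$$D(H)=\langle\mathcal R_{\mathcal B},\mathcal B(1),\dots,\mathcal B(r-1)\rangle .$$
For $\mathcal B=p_\pm^*D(Y_\pm)$, Orlov's theorem [Or2, Proposition 2.10] gives $\mathcal R_{\mathcal B}\simeq D(Z_\pm)$.

Suppose $\mathcal B=\langle\mathcal A,\mathcal A'\rangle$. Mutate $\mathcal R_{\mathcal B}$ through $\mathcal A(1)$. Then move $\mathcal A(1)$ to the right end by the inverse Serre functor, where it becomes $\mathcal A(r)$. The result is the decomposition for $\mathcal B'=\langle\mathcal A',\mathcal A(1)\rangle$. Hence $\mathcal R_{\mathcal B}\simeq\mathcal R_{\mathcal B'}$, and Theorem C completes the proof. ∎
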